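\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\B{\mathbb B}
\def\D{\mathbb D}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\p{\partial}
\def\bp{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Infinite energy singularities of Hermitian-Yang-Mills connections and filtrations of reflexive sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study isolated singularities of Hermitian-Yang-Mills connections in complex dimension $n\geq 3$ without assuming finite energy. A monotonicity formula shows that the energy outside the ball of radius $r$ is either bounded or at least of order $r^{-2n}$. When it is of this order, the curvature has a unique tangent, which is a diagonal Green's function pole. Weighted filtrations of the stalk of the underlying reflexive sheaf correspond bijectively to a class of such poles, which we call algebraic. Not every pole is algebraic, but every pole is a limit of algebraic ones. On a compact K\"ahler manifold we obtain a Kobayashi-Hitchin correspondence with poles at points, and we relate the possible residues to the Harder-Narasimhan filtration.
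\end{abstract}
\tableofcontents

\section{Introduction}

Consider a K\"ahler manifold $(X,\omega)$ of dimension $n\geq 3$, a discrete subset $S$, and a Hermitian bundle $(E,H)$ of rank $k$ over $X\setminus S$. A smooth unitary connection $A$ on $E$ is \emph{Hermitian-Yang-Mills} if
\begin{equation}\label{hym}
F_A^{0,2}=0,\qquad \sqrt{-1}\Lambda_\omega F_A=\mathrm{const}\cdot\mathrm{Id}.
\end{equation}
Equivalently, $H$ is a \emph{Hermitian-Einstein metric} on the holomorphic bundle $(E,\bp_A)$. The connection is \emph{admissible} if in addition $F_A$ is square integrable near $S$.

Admissible singularities are by now well understood. Bando and Siu \cite{BS} related them to reflexive sheaves, and Price's monotonicity formula \cite{Price} gives them tangent cones \cite{Tian}. Jacob, S\'a Earp and Walpuski \cite{JSW} and Chen and Sun \cite{CS1} identified the tangent cone for certain sheaves. Chen and Sun \cite{CS2} then proved in general that it is unique and is determined by the stalk of the sheaf, through a Harder-Narasimhan-Seshadri filtration. All these results assume finite energy.

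The sheaf exists without this assumption. Since $n\geq 3$, every holomorphic bundle on $X\setminus S$ extends to a reflexive sheaf $\E$ on $X$ \cite{Trautmann,FG,Siu}. So one can ask which isolated singularities the equation (\ref{hym}) itself allows, and to what extent they are algebraic. For line bundles this is a question about harmonic functions, and the first answer is B\^ocher's theorem. The non-abelian theory is classical on Riemann surfaces and along divisors \cite{MS,Simpson2,Mochizuki}, where it leads to parabolic bundles. We know of no such theory at points in higher dimensions. This paper develops one, for the lowest rate at which the energy can diverge.

The following conventions hold throughout.
\begin{itemize}
\item We write $dd^c=\sqrt{-1}\p\bp$, $\Delta=\Lambda_\omega dd^c$ and $R_H=\sqrt{-1}F_A$. The volume form is $\omega^n/n!$.
\item $B\subset\C^n$ is a ball centered at $0$, $B^*=B\setminus\{0\}$, and $B_r=\{|z|<r\}$. Both $\omega$ and $\E$ are defined near $\overline B$, $\E$ is locally free away from $0$, and $\omega=\omega_0+O(|z|)$ with $\omega_0=dd^c|z|^2$.
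\item In local statements the constant in (\ref{hym}) is zero. This is arranged by multiplying $H$ by a positive function that is smooth across $0$.
\item $\Gamma=|z|^{2-2n}$, and $c_n=\int_{|z|>1}|dd^c\Gamma|^2$, computed with $\omega_0$. The Dirichlet Green's function of $(B,\omega)$ with pole at $0$ is denoted by $G$, and is normalized so that $G/\Gamma\to1$ at $0$.
\end{itemize}

\begin{thm}\label{thmA}
Let $A$ be any Hermitian-Yang-Mills connection over $\overline B\setminus\{0\}$.
\begin{enumerate}[(1)]
\item The limit
$$\Theta(A)=\lim_{r\to0}r^{2n}\int_{B\setminus B_r}|F_A|^2\in[0,\infty]$$
exists, and it is zero if and only if $A$ is admissible.
\item If $\Theta(A)<\infty$, there is a unique vector $\alpha=(\alpha_1\geq\dots\geq\alpha_k)$ such that, in some measurable unitary frame,
$$\lim_{r\to0}r^{2n}\int_{B\setminus B_r}\big|\sqrt{-1}F_A+\diag(\alpha)\,dd^c\Gamma\big|^2=0.$$
In particular $\Theta(A)=c_n|\alpha|^2$.
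\end{enumerate}
\end{thm}

If $\Theta(A)<\infty$ we say that $H$ has a \emph{tame pole} with \emph{residue} $\alpha(H)=\alpha$.

\begin{rmk}\label{rmkA}
\begin{itemize}
\item By (1), the bound $|F_A|=o(|z|^{-2n})$ already implies that $A$ is admissible, so that the results of \cite{CS2} apply. We will see that $F_A\in L^1$ also suffices. The metric $e^{\Gamma}$ on the trivial line bundle shows that the exponent is sharp.
\item There is no such gap for $n=2$. Instantons pulled back from a Hopf surface \cite{BH} have logarithmically divergent energy.
\end{itemize}
\end{rmk}

A \emph{weighted filtration} $\Phi$ of the stalk $\E_0$ is a chain of saturated submodules $0=\Phi_0\subsetneq\dots\subsetneq\Phi_l=\E_0$ together with real weights $\beta_1<\dots<\beta_l$. Its \emph{type} is the decreasing vector in $\R^k$ in which $\beta_j$ occurs $\operatorname{rank}(\Phi_j/\Phi_{j-1})$ times. If $H$ is tame, then for each non-zero germ $\sigma\in\E_0$ the function $\log|\sigma|^2_H$ is asymptotic in the mean to $w_H(\sigma)\Gamma$ for a real number $w_H(\sigma)$. The sublevel sets of $w_H$ form a weighted filtration $\Phi_H$. We call the pole \emph{algebraic} if the type of $\Phi_H$ equals $\alpha(H)$, so that holomorphic germs account for the whole residue.

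Fix a smooth Hermitian metric $h$ on $\E|_{\p B}$. Let $\M$ be the set of tame Hermitian-Einstein metrics on $\E|_{B^*}$ which extend continuously to $\p B$ with value $h$, with the topology of $C^\infty_{loc}(B^*)$. Our main result describes this space.

\begin{thm}\label{thmB}
\begin{enumerate}[(1)]
\item For every $m\geq0$ the set $\{H\in\M:|\alpha(H)|\leq m\}$ is compact.
\item The map $H\mapsto\Phi_H$ is a bijection from the algebraic elements of $\M$ to the weighted filtrations of $\E_0$.
\item Every $H\in\M$ is a limit of algebraic elements of $\M$ with the same residue as $H$.
\item For $\E=\mathcal O^{\oplus2}$ and the standard $h$, some elements of $\M$ are not algebraic.
\end{enumerate}
\end{thm}

Now let $X$ be compact and connected, and let $\E$ be a reflexive sheaf which is locally free outside the finite set $S$. We normalize degrees by
$$\deg\F=\frac1{(n-1)(2\pi)^{n-1}}\int_Xc_1(\F)\wedge\omega^{n-1}.$$
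Weighted filtrations $\Phi=(\Phi_x)_{x\in S}$ of the stalks induce weighted filtrations on each saturated subsheaf $\F$. Let $\deg_\Phi\F$ be $\deg \F$ minus the sum of all the entries of their types. This degree defines stability and polystability of $(\E,\Phi)$ in the usual way. Let $\mu=(\mu_1\geq\dots\geq\mu_k)$ be the Harder-Narasimhan slopes of $\E$, repeated with multiplicity. For $v\in\R^k$, let $v^0$ be obtained by subtracting the mean from each entry.

\begin{thm}\label{thmC}
\begin{enumerate}[(1)]
\item $\E|_{X\setminus S}$ has a Hermitian-Einstein metric with an algebraic pole with filtration $\Phi_x$ at each $x\in S$ if and only if $(\E,\Phi)$ is polystable.
\item Let $\alpha^x\in\R^k$, $x\in S$, be decreasing vectors with sum $\alpha$. If there is a Hermitian-Einstein metric with tame poles of residues $\alpha^x$, then
\begin{equation}\label{major}
\mu^0_1+\dots+\mu_q^0\leq\alpha_1^0+\dots+\alpha_q^0\qquad(0<q<k).
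\end{equation}
If all these inequalities are strict, then such a metric exists, and its poles can be taken to be algebraic.
\end{enumerate}
\end{thm}

This gives an analogue of the Atiyah-Bott formula \cite{AB} in which the instability is concentrated at a point.

\begin{cor}\label{corD}
Let $\E$ be any holomorphic vector bundle on $X$, and let $x\in X$. Then $\E|_{X\setminus\{x\}}$ has Hermitian-Einstein metrics with a tame pole at $x$, and the infimum of $\Theta$ over these metrics is $c_n|\mu^0|^2$.
\end{cor}

The closest earlier results that we know concern other equations: Weinstein's harmonic maps with prescribed singularities \cite{Weinstein}, and the characterization of Dirac singularities of monopoles by Mochizuki and Yoshino \cite{MY}. The existence theorems of Simpson \cite{Simpson1} and Wu and Zhang \cite{WZ} on non-compact manifolds take a background metric as given. Theorem \ref{thmC} uses Simpson's theorem, with the background metric supplied by Theorem \ref{thmB}.

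We close with an outline of the proofs. The rescaled connections have unbounded energy, so Uhlenbeck compactness, on which \cite{CS1,CS2} rest, is not available. Its first replacement is a monotonicity formula which runs in the opposite direction to Price's and is an equality for the Green's function. The second is the Riesz decomposition of the subharmonic functions that compare $H$ with an admissible metric. This produces the residue, and a Bott-Chern computation turns it into strong convergence of the curvature.

The hardest statement is Theorem \ref{thmB} (3). The eigenspaces of $H$ form an almost holomorphic flag, but the flag has unbounded complexity as $r\to0$. So we cannot pass to a weakly holomorphic limit as Uhlenbeck and Yau do \cite{UY}. We need instead a meromorphic flag that approximates it with exponentially small error at each scale. Such approximations exist on most complex lines. We assemble them by a numerically stable version of the low degree test of Polishchuk and Spielman \cite{PS} from coding theory; the resulting statement is close in spirit to Gonchar's work on rapid rational approximation \cite{Gonchar}. A Liouville argument then shows that the corresponding algebraic poles converge to $H$.

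\section{Preliminaries}

\subsection{Comparison metrics and filtrations}

Let $H$ and $H'=He^s=H(e^s\cdot,\cdot)$ be Hermitian metrics on a $k$-dimensional vector space. Let $\lambda_1\geq\dots\geq\lambda_k$ be the eigenvalues of $s$, and put
$$u_p(H,H')=\lambda_1+\dots+\lambda_p,\qquad d(H,H')=|s|=\Big(\sum\lambda_i^2\Big)^{1/2}.$$
Each $\lambda_i$ is $1$-Lipschitz in each argument with respect to $d$. The distance $d$ makes the space of metrics a symmetric space of non-positive curvature, with geodesics $He^{ts}$. So the distance between two geodesics is a convex function, and for $t\in[0,1]$
\begin{equation}\label{cat}
d(H'',He^{ts})^2\leq(1-t)\,d(H'',H)^2+t\,d(H'',H')^2-t(1-t)\,d(H,H')^2.
\end{equation}
For a basis $e=(e_i)$ and $b\in\R^k$, let $M(e,b)$ be the metric for which $e$ is orthogonal and $\log|e_i|^2=b_i$. An upper bound on $\lambda_1$ and a lower bound on $u_k$ together bound $d$. Hence for $\epsilon\geq0$
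\begin{equation}\label{frame}
\left.\begin{array}{l}\log|e_i|_H^2\leq b_i+\epsilon\ \text{ for all }i\\[2pt] \log|e_1\wedge\dots\wedge e_k|_H^2\geq\sum b_i-\epsilon\end{array}\right\}\ \Longrightarrow\ d(M(e,b),H)\leq C(1+\epsilon).
\end{equation}

A \emph{frame} of $\E_0$ will mean $k$ germs which are independent over the field of meromorphic germs. A frame $e$ and a vector $b$ define a weighted filtration $\Phi(e,b)$, in which $\sum f_ie_i$, with $f_i$ meromorphic, has weight $\max\{b_i:f_i\neq0\}$. Every weighted filtration is of this form.

Fix sections $t_1,t_2,\dots$, finite in number, which generate $\E$ near $\overline B$, and a generator $\tau$ of the line bundle $\det\E$. Let $K$ be the quotient metric defined by the $t_j$ away from $0$. Every germ in $\E_0$ has bounded $K$-norm. By the Cauchy-Binet formula $|\tau|_K^2=e^{-\varphi}$, where
$$\varphi=\log\sum|t_{j_1}\wedge\dots\wedge t_{j_k}/\tau|^2.$$
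The terms have no common zero except possibly $0$, so $C\log|z|-C\leq\varphi\leq C$ near $0$. For any metric $H$ we have
\begin{equation}\label{KH}
\lambda_1(K,H)\leq\log\sum|t_j|_H^2,\qquad u_k(K,H)=\log|\tau|_H^2+\varphi.
\end{equation}
The forms $R_K$ and $dd^c\varphi$ are the pull-backs, by a holomorphic map to a Grassmannian, of the universal curvature and of a K\"ahler form. Therefore
\begin{equation}\label{RK}
|R_K|\leq C\Delta\varphi,\qquad|\tr R_K^2\wedge\omega^{n-2}|\leq C(dd^c\varphi)^2\wedge\omega^{n-2}.
\end{equation}

\subsection{A monotonicity formula}

Near $0$ write $\omega=dd^c\rho$ with $\rho=|z|^2+O(|z|^3)$. Then $|\p\rho|^2\leq\rho(1+C_0\sqrt\rho)$ for some $C_0\geq 0$. For a Hermitian-Einstein metric on $B^*$ with curvature $R$, and for small $t>0$, define
$$P(t)=\frac1{(n-2)!}\int_{\rho=t}d^c\rho\wedge\tr R^2\wedge\omega^{n-3}.$$

\begin{prop}\label{mono}
For $t<t'$ we have $P(t)=P(t')+\int_{t<\rho<t'}|R|^2$. The function $t^n(1+C_0\sqrt t)^{-2n}P(t)$ is non-increasing in $t$.
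\end{prop}

\begin{proof}
The form $\tr R^2$ is closed, and since $\Lambda R=0$ we have $\tr R^2\wedge\frac{\omega^{n-2}}{(n-2)!}=-|R|^2\frac{\omega^n}{n!}$. Stokes' theorem gives the first claim.

At a given point choose a unitary basis whose first $n-1$ vectors span $\ker\p\rho$, and let $R'$ be the restriction of $R$ to this hyperplane. Its trace is $-R_{n\bar n}$, so
$$d\rho\wedge d^c\rho\wedge\tr R^2\wedge\frac{\omega^{n-3}}{(n-3)!}=|\p\rho|^2\big(|R_{n\bar n}|^2-|R'|^2\big)\frac{\omega^n}{n!}.$$
The Cauchy-Schwarz inequality gives $|R_{n\bar n}|^2\leq(n-1)|R'|^2$, and hence
$$|R_{n\bar n}|^2-|R'|^2\leq\frac{n-2}n\big(|R_{n\bar n}|^2+|R'|^2\big)\leq\frac{n-2}n|R|^2.$$
By the coarea formula $nP(t)\leq-t(1+C_0\sqrt t)P'(t)$, which is the second claim.
\end{proof}

\subsection{PDE estimates}

We use two standard results.

\begin{thm}\label{known}
\begin{enumerate}[(1)]
\item \emph{(Donaldson \cite{Donaldson2})} On a holomorphic bundle over a compact connected K\"ahler manifold with non-empty boundary, every smooth metric along the boundary extends to a metric with $\Lambda R=0$.
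\item \emph{(\cite[Proposition 1]{BS}, \cite[Appendix C]{JW})} A family of Hermitian-Einstein metrics on a fixed holomorphic bundle, at locally uniformly bounded distance from a smooth metric, is bounded in $C^\infty_{loc}$.
\end{enumerate}
\end{thm}

A holomorphic section $\sigma$ of a Hermitian bundle satisfies
\begin{equation}\label{PL}
dd^c\log|\sigma|^2\geq-\langle R\sigma,\sigma\rangle/|\sigma|^2,
\end{equation}
so $\log|\sigma|^2$ is subharmonic if $\Lambda R=0$. Suppose $H$ and $H'$ are Hermitian-Einstein. Apply this to the identity map of $\mathrm{Sym}^j\Lambda^p\E$, with $H$ on the source and $H'$ on the target, divide by $j$, and let $j\to\infty$. We find that $u_p(H,H')$ is subharmonic. Also $u_k$ is harmonic. Since $d$ is the maximum of $\sum c_i\lambda_i$ over decreasing unit vectors $c$, summation by parts shows that $d(H,H')$ is subharmonic too.

For small $r$ put $N=r^{2-2n}$. To \emph{rescale} is to pull back by $z\mapsto rz$ and divide $\omega$ by $r^2$. We keep the same letters for rescaled objects, and write $\B_\kappa$ for the ball of radius $\kappa$ in the rescaled coordinates. As $r\to0$ we have $\omega\to\omega_0$, and $G/N\to\Gamma$ smoothly away from $0$. For metrics which may depend on $r$, we write $H\approx H'$ on a set if, after rescaling, $d(H,H')/N\to0$ locally in measure there. If no set is named it is $\C^n$.

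\begin{lem}\label{bocher}
Let $u\not\equiv-\infty$ be subharmonic on a punctured ball, with $u\leq CG$ near $0$. There is a real number $\res u$ such that $u-(\res u)G$ extends subharmonically across $0$, and its Laplacian has no atom there. After rescaling, $u/N\to(\res u)\Gamma$ in $L^1_{loc}(\C^n)$.
\end{lem}

\begin{proof}
The function $u-CG$ is bounded above near $0$, so it extends subharmonically. Removing the atom of its Riesz measure defines $\res u$. Up to a harmonic function, the remainder is $-\int G(\cdot,y)\,d\nu(y)$ for a finite positive measure with $\nu(\{0\})=0$. The integral $r^{-2}\int_{B_r}G(\cdot,y)$ is uniformly bounded, and tends to $0$ for $y\neq0$. Dominated convergence finishes the proof.
\end{proof}

The next result converts information on the size of a metric into strong convergence of its curvature.

\begin{prop}\label{energy}
Let $g>0$ be an $\omega_0$-harmonic function on an open set $U\subset\C^n\setminus\{0\}$, and let $m\geq0$. For a sequence $r\to0$ let $H=Ke^s$ be Hermitian-Einstein metrics, possibly depending on $r$, whose rescaled domains exhaust $U$. Suppose $|s|/N$ is locally uniformly bounded and converges to $mg$ in $L^1_{loc}(U)$. Then, with norms taken with respect to $H$,
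$$\frac{R_H}N+\frac s{Ng}\,dd^cg\longrightarrow0\quad\text{in }L^2_{loc}(U).$$
\end{prop}

\begin{proof}
We use the Bott-Chern transgression as in \cite{Donaldson1}. Let $\p_t$ and $R_t$ belong to the metric $Ke^{ts}$, and put $q_t=\sqrt{-1}\tr(\p_ts\wedge\bp s)$. From $\dot R_t=\sqrt{-1}\bp\p_ts$ we get
$$\tr(s\dot R_t)=q_t-\tfrac12dd^c|s|^2,\qquad\frac d{dt}\tr R_t^2=-2dd^c\tr(sR_t).$$
Put $f=|s|/N$, $Q=N^{-2}\int_0^1q_t\,dt$ and $Q'=2N^{-2}\int_0^1(1-t)q_t\,dt$. Integrating in $t$ gives
\begin{align}
N^{-2}\tr(sR_H)&=Q-\tfrac12dd^cf^2+N^{-2}\tr(sR_K),\label{bc1}\\
N^{-2}\tr R_H^2&=-dd^cQ'+N^{-2}\big(\tr R_K^2-2dd^c\tr(sR_K)\big).\label{bc2}
\end{align}
On compact subsets of $U$ we have $|\varphi|\leq C\log N$. By (\ref{RK}) and the Chern-Levine-Nirenberg inequality, $R_K$ and $\tr R_K^2\wedge\omega^{n-2}$ have local $L^1$ norm $O(\log^2N)$. So the terms containing $R_K$ tend to zero as currents, in (\ref{bc2}) after wedging with $\omega^{n-2}$.

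Let $\gamma=\sqrt{-1}\p f\wedge\bp f$. The identity $|s|\,\bp|s|=\tr(s\bp s)$ and the Cauchy-Schwarz inequality give $N^{-2}q_t\geq\gamma$ almost everywhere. Hence
$$0\leq Q'-\gamma\leq2(Q-\gamma).$$
Since $\Lambda R_H=0$ and $g$ is harmonic, the trace of (\ref{bc1}) shows that $\Lambda Q\to m^2|\p g|^2$ weakly. Now $|\p f|^2\leq\Lambda Q$, and the Dirichlet integral is lower semicontinuous. It follows that $f\to mg$ strongly in $W^{1,2}_{loc}$, and that $Q-\gamma\to0$ in $L^1_{loc}$. So both $Q$ and $Q'$ converge to $m^2\sqrt{-1}\p g\wedge\bp g$.

We insert this in (\ref{bc1}) and (\ref{bc2}), and use $dd^c(\sqrt{-1}\p g\wedge\bp g)=-(dd^cg)^2$. This gives the weak limits
$$N^{-2}\tr(sR_H)\to-m^2g\,dd^cg,\qquad N^{-2}|R_H|^2\to m^2|dd^cg|^2.$$
Expanding the square, we see that $|R_H/N+(s/Ng)\,dd^cg|^2$ converges weakly to $(m^2-2m^2+m^2)|dd^cg|^2=0$.
\end{proof}

Finally we construct solutions.

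\begin{prop}\label{exist}
Let $e$ be a frame and $b_1\geq\dots\geq b_k$. There is a Hermitian-Einstein metric $H$ on $B^*$, continuous up to $\p B$ with value $h$, such that near $0$
\begin{equation}\label{barriers}
\log|t_j|_H^2\leq b_1G+C,\quad\log|\tau|_H^2\geq\Big(\sum b_i\Big)G-C,\quad\log|e_i|_H^2\leq b_iG+C.
\end{equation}
\end{prop}

\begin{proof}
Choose $\overline B_{\delta_0}\subset B$ near which the $e_i$ are defined. Let $K'$ be the quotient metric on $B_{\delta_0}\setminus\{0\}$ defined by the spanning family consisting of the vectors $\exp(-b_iG/2)e_i$ and $\exp(-b_1G/2)t_j$. These vectors have norm at most one. Any $k$ of the weights used have sum at least $\sum b_i$. So by the Cauchy-Binet formula $K'$ satisfies (\ref{barriers}).

For $\delta\leq\delta_0$, let $H_\delta$ be the Hermitian-Einstein metric on $\overline B\setminus B_\delta$ with boundary values $h$ and $K'$. By the maximum principle the first two inequalities in (\ref{barriers}) hold for $H_\delta$ on its whole domain, uniformly in $\delta$. By (\ref{KH}) they bound $d(K,H_\delta)$ on compact subsets of $\overline B\setminus\{0\}$. The maximum principle on $B_{\delta_0}\setminus B_\delta$ then gives the third inequality, and on $B\setminus B_{\delta_0}$ it gives $d(H_\delta,H_{\delta_0})\leq CG$. By Theorem \ref{known} (2) a subsequence converges as $\delta\to0$, and the limit has the required properties.
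\end{proof}

We denote by $H_0$ a solution with $b=0$. By (\ref{KH}), $d(K,H_0)=O(\log(1/|z|))$ near $0$.

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thmA}}

By Proposition \ref{mono}, $t^nP(t)$ has a limit as $t\to0$. Since $\rho/|z|^2\to1$, this limit is $\Theta(A)$. If it is zero, then monotonicity gives $P\leq0$. Thus $\int_{t<\rho<t'}|R|^2\leq-P(t')$ for all $t<t'$, and $A$ is admissible. The converse is clear, so (1) is proved.

If $\Theta(A)<\infty$, then the integrals $\int_{B_{2r}\setminus B_r}|R_H|$ are bounded, by the Cauchy-Schwarz inequality.

\begin{lem}\label{growth}
If these integrals are bounded, then $d(K,H)=O(\Gamma)$ near $0$. If they tend to zero, then $d(K,H)=o(\Gamma)$.
\end{lem}

\begin{proof}
By (\ref{PL}), the function $u=\log(1+\sum|t_j|_H^2+|\tau|_H^{-2})$ is non-negative and subharmonic, and $dd^cu\geq-C|R_H|\omega_0$. Let $\bar u(t)$ be its mean over the sphere $|z|^2=t$. Take the trace of $dd^cu$ over the complex tangent spaces of this sphere and average over $U(n)$. The result is $(n-1)\bar u'(t)$. So $-\bar u'(t)$ is at most a constant times the mean of $|R_H|$, and
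$$\bar u(t)-\bar u(4r^2)\leq Cr^{2-2n}\int_{B_{2r}\setminus B_r}|R_H|\qquad(r^2\leq t\leq4r^2).$$
Summing over dyadic shells and using the mean value inequality, we get $u=O(\Gamma)$, respectively $u=o(\Gamma)$. Now apply (\ref{KH}).
\end{proof}

Let $H$ be any Hermitian-Einstein metric with $d(K,H)=O(\Gamma)$. Lemma \ref{bocher} applies to $u_p(H_0,H)$, and we define $\alpha$ by
$$\alpha_1+\dots+\alpha_p=\res u_p(H_0,H).$$
After rescaling,
\begin{equation}\label{eigen}
\lambda_i(H_0,H)/N\to\alpha_i\Gamma\quad\text{and}\quad\lambda_i(K,H)/N\to\alpha_i\Gamma\quad\text{in }L^1_{loc},
\end{equation}
with uniform bounds on compact subsets of $\C^n\setminus\{0\}$. Write $H=Ke^s$, and choose a measurable $H$-unitary frame which diagonalizes $s$ with decreasing entries. Proposition \ref{energy}, with $g=\Gamma$ and $m=|\alpha|$, gives
$$\int_{B_{2r}\setminus B_r}|R_H+\diag(\alpha)\,dd^c\Gamma|^2=o(r^{2n-4}N^2)=o(r^{-2n}).$$
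Summing over dyadic shells proves the limit in (2). The vector $\alpha$ is unique because it can be read off from the eigenvalues of the radial component of $R_H$. This proves Theorem \ref{thmA}.

We have also shown that $H$ is tame if and only if $d(K,H)=O(\Gamma)$. If $F_A\in L^1$, then Lemma \ref{growth} gives $\alpha=0$, so $A$ is admissible, as claimed in Remark \ref{rmkA}.

\subsection{Algebraic poles}

For $H,H'\in\M$, Lemma \ref{bocher} and the maximum principle give
\begin{equation}\label{compare}
d(H,H')\leq\big(\res d(H,H')\big)\,G\quad\text{on }B^*.
\end{equation}
So $|\alpha(H)|\leq m$ is equivalent to $d(H_0,H)\leq mG$, and Theorem \ref{thmB} (1) follows from Theorem \ref{known} (2).

For tame $H$ and $0\neq\sigma\in\E_0$ put $w_H(\sigma)=\res\log|\sigma|_H^2$. Then $w_H(\sigma+\sigma')\leq\max(w_H(\sigma),w_H(\sigma'))$. Also $w_H(f\sigma)=w_H(\sigma)$ for a non-zero holomorphic germ $f$, since $\res\log|f|^2=0$. So $w_H$ does define a weighted filtration $\Phi_H$.

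\begin{lem}\label{alg}
Let $H$ be tame, $e$ a frame and $b\in\R^k$. The following are equivalent.
\begin{enumerate}[(a)]
\item $w_H(e_i)\leq b_i$ for all $i$, and $\sum\alpha_i(H)\geq\sum b_i$.
\item $H\approx M(e,bG)$.
\item The pole is algebraic and $\Phi_H=\Phi(e,b)$.
\end{enumerate}
\end{lem}

\begin{proof}
The section $e_1\wedge\dots\wedge e_k$ is a holomorphic multiple of $\tau$. So by (\ref{KH}), $\res\log|e_1\wedge\dots\wedge e_k|_H^2=\sum\alpha_i(H)$. Thus (a) implies (b), by (\ref{frame}). In the same way $K\approx M(e,0)$. Given (b), it follows from (\ref{eigen}) that $\alpha(H)$ is the decreasing rearrangement of $b$. Also $w_H(\sum f_ie_i)=\max\{b_i:f_i\neq0\}$, so (c) holds. Finally (c) implies (a) by definition.
\end{proof}

The metric of Proposition \ref{exist} is tame by (\ref{KH}), and it satisfies (a). So every weighted filtration $\Phi$ comes from an algebraic element of $\M$. If $H$ and $H'$ are two such elements, then $H\approx H'$ by (b), and $H=H'$ by (\ref{compare}). This proves Theorem \ref{thmB} (2). We write $H_\Phi$ for this element. The same argument gives
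\begin{equation}\label{lipschitz}
d(H_{\Phi(e,b)},H_{\Phi(e,b')})\leq|b-b'|\,G.
\end{equation}

\subsection{Density of algebraic poles}

Throughout this subsection we fix a sequence $r\to0$ and work in rescaled coordinates. All objects may depend on $r$. A statement holds on \emph{most} of a set if it fails only on a subset of measure $o(1)$. For a function or a matrix $\phi$ we write $\phi\preceq e^{cN}$ if $|\phi|\leq e^{cN+o(N)}$ on most of its domain.

A meromorphic function on a bounded domain is \emph{slow} if it is a quotient $p/q$ of holomorphic functions with
$$\sup(|p|+|q|)\leq e^{o(N)},\qquad1/q\preceq1.$$
Sums and products of slow functions are slow. A \emph{coordinate disc} of a ball or a polydisc is its intersection with a complex line parallel to a coordinate axis. When a statement is made for many discs at once, all the $o(\cdot)$ terms are understood to be uniform in the disc. By Fubini's theorem, a slow function is slow on most coordinate discs.

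We will use three elementary facts.
\begin{enumerate}[(F1)]
\item If $f$ is holomorphic, $\sup|f|\leq e^{CN}$ and $f\preceq e^{cN}$, then $|f|\leq e^{cN+o(N)}$ on compact subsets. This is the mean value inequality for $\log|f|$.
\item Let $f$ be a polynomial of degree $o(N)$ which either has supremum one on the unit polydisc, or is monic in one variable with uniformly bounded roots. Then on bounded sets $|f|\leq e^{o(N)}$ and $1/f\preceq1$. Indeed, both $\sup\log|f|$ and $\int|\log|f||$ are at most $C\deg f$.
\item A polynomial in one variable of degree less than $m$, bounded by $\eta$ on the set $\{z^m=a^m\}$, is bounded by $m\eta$ on $\{|z|\leq|a|\}$. This follows from the discrete Fourier transform.
\end{enumerate}

\subsubsection{A low degree test}

\begin{prop}\label{ldt}
Let $c\geq0$, $\kappa'<\kappa$, and let $\phi$ be measurable on $\B_\kappa$. Suppose that on most coordinate discs $\ell$, in each of the $n$ directions, there is a slow function $\phi_\ell$ with $\phi-\phi_\ell\preceq e^{-cN}$ on $\ell$. Then there is a slow function $\psi$ on $\B_{\kappa'}$ with $\phi-\psi\preceq e^{-cN}$.
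\end{prop}

\begin{proof}
Let $\D_a\subset\C$ be the disc of radius $a$. We first assume the hypothesis on $\D_{24}^n$, and find polynomials $f$ and $g$, with $f$ as in (F2), such that
\begin{equation}\label{local}
\sup_{\D_1^n}|g|\leq e^{o(N)},\qquad f\phi-g\preceq e^{-cN}\ \text{ on }\D_1^n.
\end{equation}
Put $d_0=\lceil(c+1)N\rceil$ and $m=3d_0$. Call a quantity \emph{negligible} if it is bounded by $e^{-cN+o(N)}$.

\emph{Step 1. Reduction to rational functions.} Write $\phi_\ell=p/q$. By Jensen's formula $q$ has $o(N)$ zeros in $\D_{12}$. Let $q_\ell$ be the monic polynomial with these zeros. The maximum principle and Harnack's inequality give $\log|q/q_\ell|=o(N)$ on $\D_6$. Let $p_\ell$ be the Taylor polynomial of degree $d_0$ of $pq_\ell/q$. The error on $\D_2$ is at most $3^{-d_0}e^{o(N)}$, which is negligible. So on $\D_2$ we may replace $\phi_\ell$ by $p_\ell/q_\ell$. After a small perturbation the coefficients lie in a fixed countable set, and then they can be chosen measurably in $\ell$.

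Call $\ell$ \emph{good} if $\phi_\ell$ is defined. There is a set $Z\subset\D_2^n$ of measure $o(1)$ such that at each point outside $Z$ the following hold: all $n$ discs $\ell$ through the point are good, each $\phi-\phi_\ell$ is negligible, and $|\phi|\leq e^{o(N)}$.

\emph{Step 2. The grid.} For $a\in\C^n$ with $1<|a_j|<2$ put
$$T_j=\{z_j^m=a_j^m\},\qquad Y_j=\D_1^j\times T_{j+1}\times\dots\times T_n\quad(0\leq j\leq n).$$
Give each $Y_j$ its natural probability measure. By averaging over $a$, we can choose $a$ so that $Z$ has measure $o(1)$ in every $Y_j$. The set $Y_0$ is a grid of $m^n$ points, which lie on $nm^{n-1}$ coordinate discs.

\emph{Step 3. The denominator.} We ask that a polynomial $f$ vanish on $Z\cap Y_0$, and that its restriction to each good disc $\ell$ of the grid be divisible by $q_\ell^2$. These are $o(m^n)+nm^{n-1}o(N)=o(N^n)$ linear conditions. So there is a non-zero solution of degree $o(N)$, which we normalize as in (F2).

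\emph{Step 4. The numerator.} On every disc $\ell$ of the grid, $f\phi$ agrees at \emph{all} $m$ grid points, up to a negligible error, with a polynomial of degree at most $2d_0$. If $\ell$ is good, take $fp_\ell/q_\ell$, which vanishes wherever $f$ does. If $\ell$ is not good, then all its grid points lie in $Z$, and we take zero.

On $Y_0$ expand $f\phi=\sum_\nu g_\nu(z/a)^\nu$, with $0\leq\nu_j<m$. All the discrete Fourier coefficients $g_\nu$ are bounded by $e^{o(N)}$. Taking the transform in $z_j$ first, we see that $g_\nu$ is negligible if $\nu_j>2d_0$. Let $g$ be the sum of the terms with $\nu_j\leq2d_0$ for all $j$. Then $|g|\leq e^{o(N)}$ on $\D_1^n$, and $f\phi-g$ is negligible on $Y_0$.

\emph{Step 5. Leaving the grid.} Suppose $f\phi-g$ is negligible on most of $Y_{j-1}$. Consider the discs $\ell$ in the $j$-th direction through $Y_{j-1}$. Most of them are good and have the property that $fp_\ell-gq_\ell$ is negligible at all but $o(m)$ points of $T_j$. Let $b_\ell$ be the monic polynomial vanishing at the exceptional points. Then $b_\ell(fp_\ell-gq_\ell)$ has degree at most $2d_0+o(N)<m$, and it is negligible on $T_j$. By (F3) it is negligible on $\D_1$. Dividing by $b_\ell q_\ell$ and using (F2), we find that $f\phi_\ell-g$ is negligible on most of $\D_1$. Hence $f\phi-g$ is negligible on most of $Y_j$. Since $Y_n=\D_1^n$, this proves (\ref{local}).

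\emph{Step 6. Patching.} Choose $\kappa'<\kappa''<\kappa$. Cover $\overline\B_{\kappa''}$ by finitely many polydiscs $U_\iota$ whose $24$-fold enlargements lie in $\B_\kappa$, and let $f_\iota,g_\iota$ be given by (\ref{local}). Put $f=\prod f_\iota$ and $h_\iota=g_\iota f/f_\iota$. By (F2), $\sup_{U_\iota}|h_\iota|\leq e^{o(N)}$ and $f\phi-h_\iota\preceq e^{-cN}$. By (F1), the differences $h_\iota-h_{\iota'}$ are negligible on compact subsets of the overlaps. So for a fixed partition of unity, $\bp\sum\chi_\iota h_\iota$ is negligible. Solving the $\bp$ equation on $\B_{\kappa''}$, we get a holomorphic function $g$ at negligible $L^2$ distance from $\sum\chi_\iota h_\iota$. Then $\psi=g/f$ has the required properties.
\end{proof}

\subsubsection{Holomorphic frames at a fixed scale}

Fix $H\in\M$ with residue $\alpha$, and from now on write $H=H_0e^s$.

\begin{prop}\label{frames}
For every $\kappa<1$ there are generically independent holomorphic sections $e_1,\dots,e_k$ of $\E$ over $\B_\kappa$, depending on $r$, such that $\sup|e_i|_K\leq e^{o(N)}$ and
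$$M(e,0)\approx H_0,\qquad M(e,\alpha N)\approx H_0e^{s/\Gamma}\qquad\text{on }\B_\kappa.$$
\end{prop}

\begin{proof}
\emph{Step 1. Filling in the pole.} Apply Proposition \ref{exist} on $\B_1$, with $b=0$ and boundary value $H$, and call the solution $\tilde H$. Its residue is zero. By Lemma \ref{bocher}, (\ref{compare}) and the maximum principle,
$$d(H_0,\tilde H)\leq|\alpha|\max_{\p\B_1}G,\qquad d(\tilde H,H)\leq|\alpha|\big(G-\min_{\p\B_1}G\big).$$
On $\p\B_1$ we have $G=N+o(N)$, and by (\ref{eigen}) $d(H_0,H)/N\to|\alpha|\Gamma$ in measure. So (\ref{cat}) with $t=1/\Gamma$ gives $\tilde H\approx H_0e^{s/\Gamma}$ on $\B_1$. In particular $\lambda_i(K,\tilde H)/N\to\alpha_i$ in measure. Proposition \ref{energy} with $g=1$ now gives
\begin{equation}\label{smallcurv}
R_{\tilde H}/N\to0\quad\text{in }L^2_{loc}(\B_1\setminus\{0\}).
\end{equation}

\emph{Step 2. Gauss decomposition.} We use the following observation twice. Let $g$ be a measurable matrix function on a bounded set, with $g^{\pm1}\preceq1$. Then there is a constant unitary matrix $V$ such that $Vg=YW$ on most of the set, with $Y$ lower triangular, $W$ unipotent upper triangular, and $Y^{\pm1},W^{\pm1}\preceq1$. The same holds with $gV$ in place of $Vg$. To see this, choose $V$ at random. At each point, the $p$-th leading minor has modulus at least $\|g^{-1}\|^{-p}$ times a quantity distributed like the modulus of a minor of $V$. The logarithm of the latter is integrable. So for some $V$ the inverses of all leading minors are $\preceq1$. The entries of the two factors are quotients of minors by leading minors.

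We may assume that $t=(t_1,\dots,t_k)$ is a frame, and we use it to identify $\E$ generically with $\C^k$. We have $M(t,0)\approx H_0$. Put $D=\diag(e^{\alpha_iN/2})$. By Step 1, $\tilde H\approx|DU\cdot|^2$ for a measurable unitary matrix function $U$. After a constant unitary change of the frame $t$, we can factor $U=YL$ as above. Since $\alpha$ is decreasing and $Y$ is lower triangular, $(DYD^{-1})^{\pm1}\preceq1$. Hence
\begin{equation}\label{DL}
\tilde H\approx|DL\cdot|^2,\qquad L\text{ unipotent upper triangular},\quad L\preceq1.
\end{equation}
For $i\leq j$ put $c_{ij}=(\alpha_i-\alpha_j)/2\geq0$.

\emph{Step 3. Restriction to discs.} Choose $\kappa<\kappa_1<\kappa_0<1$. We claim that on most coordinate discs $\ell$ of $\B_{\kappa_1}$ there is a unipotent upper triangular matrix $L_\ell$, with slow entries, such that
\begin{equation}\label{Lell}
L_\ell=W_\ell L,\qquad(W_\ell)_{ij}\preceq e^{-c_{ij}N}.
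\end{equation}
Let $\ell'\supset\ell$ be the corresponding disc of $\B_{\kappa_0}$. By Fubini's theorem and (\ref{smallcurv}), for most $\ell$ the disc $\ell'$ avoids $0$, the relations (\ref{DL}) hold on $\ell'$, and $\int_{\ell'}|R_{\tilde H}|=o(N)$.

Theorem \ref{known} (1), in dimension one, gives a flat metric $H_\ell=\tilde He^\sigma$ on $\E|_{\ell'}$ with $\sigma=0$ on the boundary. By (\ref{PL}), the Laplacian of $\log\tr(e^\sigma+e^{-\sigma})$ on $\ell'$ is at least $-C|R_{\tilde H}|$. Green's formula then gives $\int_{\ell'}|\sigma|=o(N)$. Using a parallel orthonormal frame, write $H_\ell=|g\cdot|^2$ with $g$ a holomorphic matrix. By the maximum principle $|g|\leq e^{CN}$.

By (\ref{DL}) we have $g=g'DL$ with $(g')^{\pm1}\preceq1$. After a constant unitary change of the parallel frame, factor $g'=Y'W'$ as in Step 2. Then
$$g=(Y'D)\,(W_\ell L),\qquad W_\ell=D^{-1}W'D.$$
This is the Gauss decomposition of $g$, and $W_\ell$ satisfies the bounds in (\ref{Lell}). Let $L_\ell$ be the unipotent factor of $g$. Its $(i,j)$ entry is $p/q$, where $q$ is the $i$-th leading minor of $g$ and $p$ is another $i\times i$ minor, both divided by $D_{11}\cdots D_{ii}$. The decomposition shows that $q^{\pm1}\preceq1$ and $p\preceq1$. By (F1) the entry is slow on $\ell$. This proves the claim.

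\emph{Step 4. Induction on superdiagonals.} Let $1\leq\nu<k$, and suppose that $L_{ij}\preceq e^{-c_{ij}N}$ whenever $0\leq j-i<\nu$. This is trivially true for $\nu=1$. If $j-i=\nu$, then since $c_{ip}+c_{pj}=c_{ij}$ we have, on most discs,
$$(L_\ell)_{ij}-L_{ij}=\sum_{i<p\leq j}(W_\ell)_{ip}L_{pj}\preceq e^{-c_{ij}N}.$$
Proposition \ref{ldt} gives slow functions $\psi_{ij}$ on a slightly smaller ball with $L_{ij}-\psi_{ij}\preceq e^{-c_{ij}N}$. Let $\Psi$ be the matrix with these entries on the $\nu$-th superdiagonal and zeros elsewhere. Multiply $L$ and all the $L_\ell$ on the right by $1-\Psi$. This preserves (\ref{Lell}), the bound $L\preceq1$, and the slowness of $L_\ell$ on most discs. The new $L$ satisfies the inductive hypothesis for $\nu+1$.

After $k-1$ steps we have a unipotent matrix $\Sigma$ with slow entries on $\B_\kappa$ such that $DL\Sigma D^{-1}\preceq1$, where $L$ is the original matrix. Since this product is unipotent, its inverse is also $\preceq1$. Let $q$ be the product of the denominators of the entries of $\Sigma$, and put $e_i=q\sum_j\Sigma_{ji}t_j$. Then $\sup|e_i|_K\leq e^{o(N)}$ and $M(e,0)\approx M(t,0)\approx H_0$. By (\ref{DL}) we also have $M(e,\alpha N)\approx\tilde H\approx H_0e^{s/\Gamma}$.
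\end{proof}

\subsubsection{Proof of Theorem \ref{thmB} (3)}

Fix $\theta\in(0,1)$. In the original coordinates, solve the Dirichlet problem on $B\setminus B_\delta$ with boundary values $H_0e^{\theta s}$, and let $\delta\to0$ along a subsequence. By the maximum principle we obtain $H^\theta\in\M$ with
\begin{equation}\label{theta}
d(H_0,H^\theta)\leq\theta|\alpha|G,\qquad d(H^\theta,H)\leq(1-\theta)|\alpha|G.
\end{equation}
By (\ref{cat}) and (\ref{eigen}) we have $H^\theta\approx H_0e^{\theta s}$. In particular $H^\theta$ has residue $\theta\alpha$.

Choose $\kappa<1$ so that $\theta\Gamma<1$ on the shell $\Omega=\B_\kappa\setminus\overline\B_{\kappa^2}$, and let $e$ be given by Proposition \ref{frames}. On most of $\Omega$, the geodesics $H_0e^{ts/\Gamma}$ and $M(e,t\alpha N)$, $0\leq t\leq1$, have endpoints at distance $o(N)$ from each other. By convexity the same is true at $t=\theta\Gamma$, so
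\begin{equation}\label{overlap}
H^\theta\approx M(e,\theta\alpha G)\quad\text{on }\Omega.
\end{equation}

Let $H'=H_{\Phi(e,\theta\alpha)}$. This is an algebraic element of $\M$ depending on $r$. Consider
$$v=\lambda_1(H^\theta,H'),\qquad v'=\max\Big(0,\ \max_i\big(\log|e_i|^2_{H'}-\theta\alpha_iG\big)\Big).$$
The harmonic function $u_k(H^\theta,H')$ has zero residue and zero boundary value, so it vanishes. Hence $0\leq v\leq2|\alpha|G$ and $d(H^\theta,H')\leq Cv$. The function $v$ is subharmonic away from $0$.

Since $w_{H'}(e_i)=\theta\alpha_i$, Lemma \ref{bocher} shows that $v'$ is subharmonic on all of $\B_\kappa$, including the origin. It is at most $CN$ on $\Omega$, and therefore on $\B_\kappa$. The inner maximum in the definition of $v'$ differs from $\lambda_1(M(e,\theta\alpha G),H')$ by at most $\log k$. So by (\ref{overlap}), $(v-v')/N\to0$ in measure on $\Omega$.

By Caccioppoli's inequality, along a subsequence $v/N$ and $v'/N$ converge in $L^2_{loc}$ to $\omega_0$-subharmonic functions on $\C^n\setminus\{0\}$ and on $\B_\kappa$ respectively. The limits agree on $\Omega$. Gluing the first outside $\B_{\kappa^2}$ to the second, we get a non-negative subharmonic function on $\C^n$ which is at most $2|\alpha|\Gamma$ near infinity. It must be zero.

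By the mean value inequality $\sup_{\p\B_1}v=o(N)$. In the original coordinates the maximum principle now gives $d(H^\theta,H')\leq o(1)G$ on $B\setminus B_r$. Together with (\ref{lipschitz}) and (\ref{theta}), this gives
$$d(H,H_{\Phi(e,\alpha)})\leq\big(2(1-\theta)|\alpha|+o(1)\big)G\quad\text{on }B\setminus B_r.$$
Let $\theta\to1$ and take a diagonal sequence. We obtain algebraic elements of residue $\alpha$ which converge to $H$ locally uniformly, and hence smoothly by Theorem \ref{known} (2). \qed

\subsection{Proof of Theorem \ref{thmC}}

A saturated subsheaf of $\E|_{X\setminus S}$ extends to a saturated subsheaf $\F$ of $\E$. Indeed, in terms of a frame near a point of $S$ it is given by a meromorphic map to a Grassmannian, and such a map extends across a point by Levi's theorem. Let $q$ be the rank of $\F$.

Let $H$ be a smooth metric on $\E|_{X\setminus S}$ which, near each $x\in S$, is tame and Hermitian-Einstein up to a conformal factor smooth across $x$. Fix a smooth metric on the line bundle $\det\F$. Let $u$ be the logarithm of the squared norm of the map $\det\F\to\Lambda^q\E$ over $X\setminus S$. The $K$-norm of this map grows at most polynomially at $x$, because $\Lambda^q\E\to(\Lambda^q\E)^{**}$ has cokernel of finite length. So Lemma \ref{bocher} applies to $u$, after adding a smooth function, and by (\ref{eigen}) its residue satisfies
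\begin{equation}\label{beta}
\beta_x(\F)\leq\alpha_1^x+\dots+\alpha_q^x,
\end{equation}
with equality for $\F=\E$. If the pole is algebraic, we can write $\Phi_x=\Phi(e,b)$ with $q$ of the $e_i$ in $\F$. Lemma \ref{alg} (b) then shows that $\beta_x(\F)$ is the sum of the entries of the type of the induced filtration.

Away from $S$, the function $u$ is locally quasi-plurisubharmonic and is smooth outside an analytic set of codimension two. So the distribution $\Delta u$ on $X$ is an $L^1$ function plus atoms of mass $-b_n\beta_x(\F)$, where $b_n=(2\pi)^n/(n-2)!$. Its total mass is zero. If $\pi$ is the orthogonal projection onto $\F$, the Gauss-Codazzi formula therefore gives
\begin{equation}\label{CW}
\frac1{b_n}\int_{X\setminus S}\big(\tr(\pi\Lambda R_H)-|\bp\pi|^2\big)=\deg\F-\sum_{x\in S}\beta_x(\F).
\end{equation}

\emph{Proof of (1).} We use the following result of Simpson \cite[Theorem 1 and Proposition 2.2]{Simpson1}. Let $H$ be a metric with bounded $\Lambda R_H$ on a holomorphic bundle over a Zariski open subset of a compact K\"ahler manifold. If the bundle is stable for the degree defined by the left side of (\ref{CW}), then there is a metric at bounded distance from $H$, with the same determinant, for which the trace-free part of $\Lambda R$ vanishes.

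Suppose $(\E,\Phi)$ is stable. Choose $H$ equal to $H_{\Phi_x}$ near each $x$. After a conformal change which is smooth on $X$, we may assume that $\tr\Lambda R_H$ is constant. The right side of (\ref{CW}) is $\deg_\Phi\F$, so Simpson's theorem gives a Hermitian-Einstein metric at bounded distance from $H$. It has the same residues and filtrations as $H$. The polystable case follows by taking direct sums.

Conversely, let $H$ be Hermitian-Einstein with algebraic poles. By (\ref{CW}), $(\E,\Phi)$ is semistable, and a saturated subsheaf of the same slope has $\bp\pi=0$. The resulting orthogonal holomorphic splitting extends across $S$ by reflexivity, and it splits each $\Phi_x$. Applying Lemma \ref{alg} (b) to a frame compatible with the splitting, we see that both summands have algebraic poles. Polystability follows by induction on the rank.

\emph{Proof of (2).} If $H$ is Hermitian-Einstein with tame poles, then (\ref{CW}) and (\ref{beta}) give
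$$\deg\F-\frac qk\deg\E\leq\alpha_1^0+\dots+\alpha_q^0.$$
For the terms of the Harder-Narasimhan filtration this is (\ref{major}). The other values of $q$ follow, since the left side of (\ref{major}) is linear between the ranks of these terms and the right side is concave in $q$.

Now suppose the inequalities are strict. At $x\in S$ take a coordinate ball $B$ and generically independent sections $t_1,\dots,t_k$ over it. Choose distinct small non-zero numbers $a_{ij}$, and put
$$e_i=\sum_j\log(1-z_1/a_{ij})\,t_j,\qquad\Phi_x=\Phi(e,\alpha^x).$$
Monodromy translates these $k^2$ logarithms by a Zariski dense lattice, so they are algebraically independent over the field of meromorphic functions on $B$. Every global subsheaf $\F$ of rank $q$ is defined over this field. Hence $\F$ meets the span of $e_{q+1},\dots,e_k$ trivially, and the induced filtration has type $(\alpha^x_1,\dots,\alpha_q^x)$. Since $\deg\F\leq\mu_1+\dots+\mu_q$, the pair $(\E,\Phi)$ is stable, and (1) applies. \qed

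\begin{proof}[Proof of Corollary \ref{corD}]
By (\ref{major}) and summation by parts, $|\mu^0|^2\leq\langle\mu^0,\alpha^0\rangle$. So $|\alpha|\geq|\mu^0|$ for every tame solution. On the other hand, for every $\epsilon>0$ the vector $\alpha=\mu^0+\epsilon(k-1,k-3,\dots,1-k)$ satisfies the strict inequalities.
\end{proof}

\subsection{Discussion and examples}

\textbf{A pole which is not algebraic.} We prove Theorem \ref{thmB} (4), using a divergent power series. Let $\E=\mathcal O^{\oplus2}$, so that $H_0$ is the standard metric. For a polynomial $\phi$, let $H_\phi\in\M$ be the algebraic element for which $(0,1)$ has weight $1$ and $(1,\phi)$ has weight $-1$. By Lemma \ref{bocher} and the maximum principle, $\det H_\phi=1$ and $H_\phi\leq e^GH_0$.

For fixed $\phi$ and $j$ we claim that $H_{\phi+(jz_1)^m}\to H_\phi$ as $m\to\infty$. On a small closed ball the sections $\sigma_m=(1,\phi+(jz_1)^m)$ converge uniformly to $(1,\phi)$. With norms taken in the corresponding metrics, the functions $\log|\sigma_m|^2+G$ are subharmonic on this ball and uniformly bounded above on its boundary. So every subsequential limit has determinant one and satisfies $w(1,\phi)\leq-1$ and $w(0,1)\leq1$. By Lemma \ref{alg} it is $H_\phi$.

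We can therefore choose $m_1<m_2<\cdots$ and $r_j\downarrow0$ alternately, so that the polynomials $\phi_j=\sum_{i\leq j}(iz_1)^{m_i}$ satisfy
$$|(1,\phi_j)|^2_{H_{\phi_j}}\leq e^{-G/2}\ \text{ on }\p B_{r_j},\qquad d(H_{\phi_j},H_{\phi_{j+1}})\leq2^{-j}\ \text{ on }B\setminus B_{r_j}.$$
The limit $H\in\M$ has determinant one, and $|(1,\phi_j)|_H^2\leq Ce^{-G/2}$ on $\p B_{r_j}$. So $H\neq H_0$, and $\alpha(H)=(a,-a)$ with $a>0$.

If $H$ were algebraic, some non-zero germ $(f,g)$ would have negative weight, and hence bounded norm. Taking the determinant with $(1,\phi_j)$ gives $|g-f\phi_j|\leq Ce^{-G/4}$ on $\p B_{r_j}$. By Cauchy's estimates, $g=f\sum_i(iz_1)^{m_i}$ as formal power series, and in particular $f\neq0$. But a formal quotient of convergent series is convergent, and this series diverges. This contradiction completes the proof of Theorem \ref{thmB}.

\medskip\noindent
\textbf{Exceptional holonomy.} The energy gap does not need a complex structure.

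\begin{prop}
Let $A$ be a $G_2$-instanton on $\overline B\setminus\{0\}\subset\R^7$, or a $Spin(7)$-instanton on $\overline B\setminus\{0\}\subset\R^8$, for the flat structure. Put $\gamma=9$ or $\gamma=8$ respectively. Then $\lim_{r\to0}r^\gamma\int_{B\setminus B_r}|F_A|^2$ exists in $[0,\infty]$, and it is zero only if $A$ has finite energy.
\end{prop}

\begin{proof}
Let $m$ be the dimension, and put $P(r)=r\int_{\p B_r}(2|\p_r\lrcorner F_A|^2-|F_A|^2)$. The stress-energy tensor is divergence free, so $P'(r)=-(m-4)\int_{\p B_r}|F_A|^2$. Every element of $\mathfrak g_2$ is conjugate into $\mathfrak{su}(3)$, and every element of $\mathfrak{spin}(7)$ into $\mathfrak{su}(4)$. Hence $|\p_r\lrcorner F_A|^2\leq c|F_A|^2$, with $c=2/3$ or $c=3/4$ respectively. Since $\gamma=(m-4)/(2c-1)$, the function $r^\gamma P(r)$ is non-increasing. We conclude as in Theorem \ref{thmA} (1).
\end{proof}

\noindent
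\textbf{What remains open.} We have not classified all isolated singularities. We say nothing about the case $\Theta=\infty$, which in rank one consists of the multipoles and the essential singularities. The non-algebraic tame poles are described only as limits, and we have no intrinsic parametrization of them. Finally, our proof of Theorem \ref{thmA} (2) uses the complex gauge group, and we do not know whether the analogous uniqueness holds for $G_2$- and $Spin(7)$-instantons.

\begin{thebibliography}{99}
\bibitem{AB} M. Atiyah, R. Bott, \emph{The Yang-Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem{BS} S. Bando, Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.
\bibitem{BH} P. Braam, J. Hurtubise, \emph{Instantons on Hopf surfaces and monopoles on solid tori}, J. Reine Angew. Math. 400 (1989).
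\bibitem{CS1} X. Chen, S. Sun, \emph{Singularities of Hermitian-Yang-Mills connections and Harder-Narasimhan-Seshadri filtrations}, Duke Math. J. 169 (2020); arXiv:1707.08314.
\bibitem{CS2} X. Chen, S. Sun, \emph{Reflexive sheaves, Hermitian-Yang-Mills connections, and tangent cones}, Invent. Math. 225 (2021); arXiv:1912.09561.
\bibitem{Donaldson1} S. Donaldson, \emph{Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
\bibitem{Donaldson2} S. Donaldson, \emph{Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992).
\bibitem{FG} J. Frisch, J. Guenot, \emph{Prolongement de faisceaux analytiques coh\'erents}, Invent. Math. 7 (1969).
\bibitem{Gonchar} A. Gonchar, \emph{A local condition for the single-valuedness of analytic functions of several variables}, Mat. Sb. 93 (1974).
\bibitem{JSW} A. Jacob, H. S\'a Earp, T. Walpuski, \emph{Tangent cones of Hermitian Yang-Mills connections with isolated singularities}, Math. Res. Lett. 25 (2018).
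\bibitem{JW} A. Jacob, T. Walpuski, \emph{Hermitian Yang-Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds}, Comm. Partial Differential Equations 43 (2018).
\bibitem{MS} V. Mehta, C. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).
\bibitem{Mochizuki} T. Mochizuki, \emph{Kobayashi-Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).
\bibitem{MY} T. Mochizuki, M. Yoshino, \emph{Some characterizations of Dirac type singularity of monopoles}, Comm. Math. Phys. 356 (2017).
\bibitem{PS} A. Polishchuk, D. Spielman, \emph{Nearly-linear size holographic proofs}, Proc. 26th ACM Symposium on Theory of Computing, 1994.
\bibitem{Price} P. Price, \emph{A monotonicity formula for Yang-Mills fields}, Manuscripta Math. 43 (1983).
\bibitem{Simpson1} C. Simpson, \emph{Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
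\bibitem{Simpson2} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
\bibitem{Siu} Y.-T. Siu, \emph{Extending coherent analytic sheaves}, Ann. of Math. 90 (1969).
\bibitem{Tian} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).
\bibitem{Trautmann} G. Trautmann, \emph{Ein Kontinuit\"atssatz f\"ur die Fortsetzung koh\"arenter analytischer Garben}, Arch. Math. 18 (1967).
\bibitem{UY} K. Uhlenbeck, S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{Weinstein} G. Weinstein, \emph{On the Dirichlet problem for harmonic maps with prescribed singularities}, Duke Math. J. 77 (1995).
\bibitem{WZ} D. Wu, X. Zhang, \emph{Hermitian-Einstein equations on noncompact manifolds}, arXiv:2406.11449.
\end{thebibliography}

\end{document}
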